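\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\ca}{{\cap}}
\newcommand{\cu}{{\cup}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{Torsion of every order in Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
So far, only finitely many primes were known to divide the order of a torsion element in the even Khovanov homology of a link. We prove that for all $n\geq 2$ and $a\geq 1$ there is an infinite family of knots, given by closed $2n$-braids, with a Khovanov homology group isomorphic to $\Z_{n^a}$. The same holds in reduced Khovanov homology. In particular, closed $4$-braids have $\Z_{2^s}$-torsion for every $s$. We deduce that every finite abelian group is a direct summand of a single Khovanov homology group of a knot, and that the Rasmussen invariants over the prime fields are linearly independent.
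\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Almost every computed example of Khovanov homology \cite{Kho1} has torsion of order two, while other orders are hard to find. Mukherjee, Przytycki, Silvero, Wang and Yang \cite{MPSWY} studied the links $T^{(k)}(m,m')$ obtained from the torus link $T(m,m')$ by adding $k$ half twists to two adjacent strands. By propagating computer calculations along $k$, they obtained infinite families with $\Z_n$-torsion for $2<n<9$ and with $\Z_{2^s}$-torsion for $s\leq 23$. They conjectured that the flat $2$-cabling of $T(2,2s+1)$ has $\Z_{2^s}$-torsion for every $s$.

Mukherjee \cite{Muk} later found torsion of orders $9$, $25$, $27$ and $81$. Mukherjee and Sch\"utz \cite{MS} used iterated connected sums to build links with a summand $\Z_{p^a}$, for all $a$ and for $p\in\{3,5,7\}$. In the other direction, Sch\"utz \cite{Sch} proved that closed $3$-braids have only $\Z_2$-torsion, as conjectured in \cite{PS}. Arbitrary torsion is known to occur in odd Khovanov homology. The corresponding question for the even theory is recorded as open in \cite{Man}.

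In this paper we answer that question, within the family of \cite{MPSWY}. For $n\geq2$, $a\geq1$ and $k\leq -2n-2a-1$ we prove that
$$H^{2a(n^2-1),\;6an^2-4a+2n-2+k}\big(T^{(k)}(2n,2an+2)\big)\cong\Z_{n^a},$$
and that the same group appears in reduced Khovanov homology. These links are $2$-cables of $T(n,an+1)$, and they are knots when $k$ is odd. The proof uses no computer calculation. The number $n$ arises as a sum of $n$ equal terms, one for each passage of the cable through a full twist.

Our bounds on Khovanov homology are proved by removing crossings from a torus braid one at a time, a scheme due to Sto\v{s}i\'c \cite{Sto1,Sto2} and refined by Ren \cite{Ren}. We quote one computation of Ren. The two maps out of the full twist that we use are eigenmaps in the sense of Elias and Hogancamp \cite{EH}. We also use the two-strand projectors of Cooper and Krushkal \cite{CK} and Rozansky \cite{Roz}, and some formal arguments about idempotents that can be found in \cite{Hog}.

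Section \ref{s2} fixes notation for complexes of tangles. Section \ref{s3} contains the main result. In Subsection \ref{ss1} we bound the lowest diagonal of the homology, in Subsection \ref{ss2} we construct the two eigenmaps, and in Subsection \ref{ss3} we compute their ratio. Subsection \ref{ss4} completes the proof and treats $\Z_{2^s}$-torsion. Section \ref{s4} is devoted to reduced homology, arbitrary finite abelian groups and Rasmussen invariants.

\section{Preliminaries}\label{s2}

We work over $\Z$ with Bar-Natan's complexes of flat tangles and dotted cobordisms \cite{BN1,BN2}. Complexes are bounded above and finite in each homological degree. We write $\Hom$ for degree preserving chain maps up to homotopy. The shift $t^iq^j$ raises the homological degree by $i$ and the quantum degree by $j$. A circle is isomorphic to $(q+q^{-1})\emptyset$, and evaluates to $A=\Z[x]/(x^2)$ with $x$ in degree $-1$. Juxtaposition denotes stacking, of complexes or of maps, with the left factor on top. Composition of maps is written $\circ$.

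Throughout, $N$ is even and $\one=\one_N$ is the trivial braid on $N$ strands. The cap $\ca_j$ joins the bottom endpoints $j,j+1$, the cup $\cu_j$ joins the top endpoints $j,j+1$, and $e_j=\cu_j\ca_j$. We identify a braid with its complex, using
$$\sigma_j=[\,\one\to tq\,e_j\,],\qquad \sigma_j^{-1}=[\,t^{-1}q^{-1}e_j\to\one\,].$$
Let $\Tr C$ be the complex of abelian groups obtained by closing up $C$. If a braid $b$ has exponent sum $w$, then the Khovanov homology of its closure is $H^{i,j}(\widehat b)=H^{i,j-w}(\Tr b)$.

Let $\eta\colon\Tr\one\to q^{-N}\Z$ be the coefficient of $x^{\otimes N}$. For a flat tangle $T$, the assignment $f\mapsto\eta\circ\Tr f$ identifies cobordisms from $T$ to $\one$ with functionals on $\Tr T$. The universal coefficient theorem then gives
\begin{equation}\label{dual}
\Hom(C,t^iq^j\one)\cong\Hom_\Z\big(H^{i,j-N}(\Tr C),\Z\big)\quad\text{if } H^{i+1,j-N}(\Tr C)=0 .
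\end{equation}

Put $\gamma_l=\sigma_1\sigma_2\cdots\sigma_l$, with $\gamma_0=\one$, and $\rho=\gamma_{N-1}$. We use the same letters on any number of strands. Recall that $\rho\sigma_j=\sigma_{j+1}\rho$ for $j\leq N-2$ and that $\rho^N$ is central. The link $T^{(k)}(N,m)$ is the closure of $\rho^m\sigma_1^k$.\footnote{In \cite{MPSWY} the word $\rho$ is written backwards. This only reverses the orientation of the link.}

Delooping and Gaussian elimination give the following equivalences, as well as their upside-down versions:
$$\ca_j\sigma_j\simeq tq^2\ca_j,\qquad \ca_j\sigma_{j\pm1}\simeq tq\,\ca_{j\pm1}\sigma_j^{-1},\qquad \ca_j\sigma_{j\pm1}\cu_j\simeq q^{-1}\one .$$
Iterating them, we obtain
\begin{gather}
\ca_j\gamma_l\simeq tq\,\gamma_{l-2}\ca_{j-1}\quad(2\leq j\leq l),\qquad \rho\cu_j\simeq tq\,\cu_{j+1}\rho\quad(j\leq N-2),\label{m1}\\
\ca_1\sigma_2\cdots\sigma_l\simeq (tq)^{l-1}\ca_l\gamma_{l-1}^{-1},\qquad \ca_1\gamma_l\simeq tq^2(tq)^{l-1}\ca_l\gamma_{l-1}^{-1}\quad(l\geq1),\label{m2}\\
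\ca_1\rho^2\simeq (tq^2)^2(tq)^{N-2}\ca_{N-1}.\label{m3}
\end{gather}
Hence $\ca_j\rho^N\simeq t^{2N-2}q^{2N}\rho^{N-2}\ca_j$. For $N=2n$ we normalize the full twist by
$$F=F_N=\Lambda_N^{-1}\rho^N,\qquad \Lambda_N=t^{2n^2-2}q^{2n^2+2n-4},$$
so that $\ca_jF_N\simeq F_{N-2}\ca_j$ and $F_N\cu_j\simeq\cu_jF_{N-2}$. Note that $F_2=\sigma_1^2$ and that $F_0$ is the shift
$$\nu=t^2q^4 .$$
For $a\geq0$ define the bigraded group
$$G_a(C)=H(\Tr(F^aC)).$$
Braids, cups and caps commute with $F$, so they can be moved cyclically inside $G_a$. In particular, if the closure in the annulus of a flat tangle $T$ has $k$ essential and $c$ inessential circles, then
\begin{equation}\label{flat}
G_a(T)\cong(q+q^{-1})^c\,G_a(\one_k).
\end{equation}

The \emph{diagonal} of a bidegree $(i,j)$, or of the shift $t^iq^j$, is $\delta=j-2i$. Thus $\delta(\Lambda_N)=N-N^2/2$. For a bigraded group $G$, let $d(G)$ be the least diagonal on which $G$ is nonzero. We write $G\succeq(d,m)$ if $d(G)\geq d$ and $G$ vanishes on the diagonal $d$ in homological degrees less than $m$. Bounds of both kinds pass from the subquotients of a filtration to the total complex.

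Finally, on two strands consider the complex
$$R=[\,\cdots\to t^{-2}q^{-5}e\to t^{-1}q^{-3}e\to q^{-1}e\,].$$
Its differentials are alternately the difference and the sum of the dots on the two arcs of $e$, the last one being the difference. Let $\varepsilon\colon R\to\one$ be the saddle, and let $R_m\subset R$ consist of the last $m$ terms. Then
\begin{equation}\label{twist}
\sigma^{-m}\simeq\Cone(\varepsilon\colon R_m\to\one).
\end{equation}
The complex $P=\Cone(\varepsilon\colon R\to \one)$ is the projector of \cite{CK}, and $Pe\simeq0\simeq eP$. We will use the standard fact that a complex with an exhaustive increasing filtration by subcomplexes, split in each degree and with contractible subquotients, is contractible.

\section{Torsion in the Khovanov homology of $T^{(k)}(2n,2an+2)$}\label{s3}

\begin{theorem}\label{main}
Let $n\geq2$, $a\geq1$ and $k\leq-2n-2a-1$. Put
$$i=2a(n^2-1),\qquad j=6an^2-4a+2n-2+k .$$
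Then $H^{i,j}(T^{(k)}(2n,2an+2))\cong\Z_{n^a}$.
\end{theorem}

Up to a shift, the group in the theorem is $G_a(\sigma_1^k\rho^2)^{0,-N}$ with $N=2n$. We will show that $G_a(\rho^2)^{0,-N}\cong\Z$, and that the twisting \eqref{twist} kills exactly the multiples of $n^a$.

\subsection{The lowest diagonal}\label{ss1}

The cube of resolutions of $\gamma_l^{\pm1}$ has terms $(tq)^{\pm|S|}e_S$, where $S\subseteq\{1,\dots,l\}$ and $e_S$ is a product of the $e_i$ with $i\in S$. The closure of $e_S$ has $N-|S|$ circles. So \eqref{flat} gives the following.

\begin{lemma}\label{cube}
If $d(G_a(\one_k))\geq-k$ for all even $k\leq N$, then $d(G_a(\gamma_l^{\pm1}))\geq-N$.
\end{lemma}

\begin{proposition}\label{width}
For all even $N$ and all $a\geq0$ we have $d(G_a(\one_N))\geq-N$. If $N\geq4$ and $a\geq1$, then $d(G_a(\sigma_j^{-1}))>-N$ for every $j$.
\end{proposition}

\begin{proof}
The case $N=0$ is clear. For $0\leq r\leq N-1$ and $1\leq i,j\leq N-1$ put
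$$W_N(r,i,j)=\ca_j\,\rho^r\gamma_{i-1}\,\cu_i .$$
We prove the following statements, for all $a\geq0$, by induction on $N\geq2$.
\begin{enumerate}
\item[(A)] $d(G_a(W_N(r,i,j)))\geq1-N^2/2$. The inequality is strict if $N\geq4$ and $(r,i,j)\neq(N-1,N-1,N-1)$.
\item[(B)] $d(G_a(\one_N))\geq-N$.
\item[(C)] $d(G_a(b))\geq-N^2/2$ for $b=\rho^r\gamma_l$ with $0\leq r\leq N$, and for $b=\rho^r\gamma_l^{-1}$ with $0\leq r\leq N+1$.
\end{enumerate}

\emph{Proof of} (B) \emph{and} (C) \emph{from} (A). Resolving the last crossing of $\rho^r\gamma_i$ gives an exact triangle
\begin{equation}\label{skein}
tq\,G_a(W_N(r,i,i))\longrightarrow G_a(\rho^r\gamma_i)\longrightarrow G_a(\rho^r\gamma_{i-1}).
\end{equation}
Statement (B) holds for $a=0$. Suppose it holds for some $a$. By (A) and \eqref{skein}, every initial subword $b$ of $\rho^N$ has $d(G_a(b))\geq-N^2/2$. The inequality is strict if $N\geq4$ and $b\neq\rho^N$. Since $G_{a+1}(\one)=\Lambda_N^{-1}G_a(\rho^N)$, we get (B) for $a+1$. Taking $b=\rho^N\sigma_{N-1}^{-1}$ gives the second assertion of the proposition, because the $\sigma_j$ are conjugate.

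We have also proved (C) for $\rho^r\gamma_l$ with $r<N$. For $\rho^N\gamma_l$ and for $\gamma_l^{-1}$ it follows from Lemma \ref{cube}. If $r\geq1$, then $\rho^r\gamma_l^{-1}$ is conjugate to
$$\sigma_{l+1}\cdots\sigma_{N-1}\rho^{r-1}=\rho^l\gamma_{N-1-l}\rho^{r-1-l},$$
hence to $\rho^{r-1}\gamma_{N-1-l}$. This proves (C).

\emph{Proof of} (A). For $N=2$ we have $W_2(r,1,1)\simeq(tq^2)^r(q+q^{-1})\emptyset$, and (A) holds. Let $N\geq4$ and $M=N-2$. We show that
$$G_a(W_N(r,i,j))\cong\mu\, G_a(Y),$$
where $\mu$ is a product of factors $tq$, $tq^2$, $q^{-1}$ and $q+q^{-1}$, and $Y$ is either some $W_M(r',i',j')$ or a braid on $M$ strands listed in (C). By induction, $d(G_a(Y))\geq-M^2/2=2N-2-N^2/2$.

The factor $tq^2$ preserves $d$, and each of the other three lowers it by one. Call the number of those other factors the \emph{cost} of $\mu$. It suffices to show that the cost is at most $2N-4$, except that it is $2N-3$ when $r=i=j=N-1$. There are three cases.

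\emph{Case 1: $j=r$.} By \eqref{m1}, $\ca_j\rho^r\simeq(tq)^{r-1}\rho^{r-1}\ca_1\rho$. If $i=N-1$, then \eqref{m2} gives
$$\ca_1\rho\gamma_{N-2}\cu_{N-1}\simeq tq^2(tq)^{N-2}(q+q^{-1})\one .$$
So $Y=\rho^{r-1}$ and the cost is $N+r-2$. This is at most $2N-4$ unless $r=N-1$. If $i\leq N-2$, then \eqref{m1} and \eqref{m2} give
$$\ca_1\rho\gamma_{i-1}\cu_i\simeq tq\,\ca_1\sigma_2\cdots\sigma_i\cu_{i+1}\rho\simeq(tq)^i\gamma_{i-1}^{-1}\rho .$$
So $Y=\rho^r\gamma_{i-1}^{-1}$ and the cost is $r+i-1\leq2N-4$.

\emph{Case 2: $j=r+1$.} Here $r\leq M$ and $\ca_j\rho^r\simeq(tq)^r\rho^r\ca_1$. If $i=1$, a circle appears, $Y=\rho^r$, and the cost is $r+1\leq N-1$. If $i\geq2$, then $\ca_1\gamma_{i-1}\cu_i\simeq tq^2(tq)^{i-2}\gamma_{i-2}^{-1}$ by \eqref{m2}. So $Y=\rho^r\gamma_{i-2}^{-1}$ and the cost is $r+i-2\leq2N-5$.

\emph{Case 3: $j\geq r+2$ or $j<r$.} By \eqref{m1} and \eqref{m3},
$$\ca_j\rho^r\simeq\begin{cases}(tq)^r\rho^r\ca_{j-r}&\text{if } j\geq r+2,\\ (tq^2)^2(tq)^{N+r-4}\rho^{r-2}\ca_{N+j-r}&\text{if } j<r.\end{cases}$$
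Either way we get $\rho^{r'}\ca_l$ with $r'\leq M-1$ and $l\geq2$, at a cost of at most $2N-5$. Next,
$$\ca_l\gamma_{i-1}\cu_i\simeq\begin{cases}
\gamma_{i-1}\cu_i\ca_{l-2}&\text{if } l\geq i+2,\\
\gamma_{i-1}&\text{if } l=i+1,\\
q^{-1}\gamma_{i-2}&\text{if } l=i,\\
tq\,\gamma_{i-3}\cu_{i-2}\ca_{l-1}&\text{if } l<i.
\end{cases}$$
This costs at most one more. After moving any remaining cap to the front, $Y$ is respectively $W_M(r',i,l-2)$, $\rho^{r'}\gamma_{i-1}$, $\rho^{r'}\gamma_{i-2}$ or $W_M(r',i-2,l-1)$.
\end{proof}

Let $S_j\colon q^{-1}e_j\to\one$ be the saddle, whose cone is $\sigma_j^{-1}$. By Proposition \ref{width}, for $N\geq4$ and $a\geq1$ the map
\begin{equation}\label{onto}
(S_j)_*\colon G_a(q^{-1}e_j)\cong(1+q^{-2})\,G_a(\one_{N-2})\longrightarrow G_a(\one_N)
\end{equation}
is onto on the diagonal $-N$. Let $\pi\colon\rho^2\to\one$ be the projection to the oriented resolution.

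\begin{proposition}\label{corner}
Let $N\geq2$ and $a\geq0$.
\begin{enumerate}
\item $G_a(\one_N)\succeq(-N,0)$, and the group $G_a(\one_N)^{0,-N}$ is cyclic.
\item $G_a(\rho^2)\succeq(-N,0)$, and $\pi$ induces an isomorphism $G_a(\rho^2)^{0,-N}\cong G_a(\one_N)^{0,-N}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) This is clear for $a=0$. For $N=2$ it follows from the standard complex $\sigma^{2a}\simeq[\one\to tq\,e\to t^2q^3e\to\cdots]$. The general case follows by induction from \eqref{onto}. Note that $G_a(\one_0)\succeq(0,0)$ as well.

(2) By (1) and \eqref{flat}, $(tq)^{|S|}G_a(e_S)\succeq(-N,|S|)$. In particular $G_a(\rho)\succeq(-N,0)$. For $N\geq4$, the three cases in the last proof give
$$G_a(W_N(1,i,i))\cong\begin{cases}tq\,G_a(\rho)&\text{if } i=1,\\ t^2q^3\,G_a(\rho)&\text{if } i=2,\\ (tq)^2\,G_a(W_{N-2}(1,i-2,i-2))&\text{if } i\geq3,\end{cases}$$
where $\rho$ has $N-2$ strands. Starting from $W_2(1,1,1)\simeq tq^2(q+q^{-1})\emptyset$, induction gives $G_a(W_N(1,i,i))\succeq(1-N,0)$.

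By \eqref{skein} and the cube of $\rho$, the kernel of $\pi$ is therefore filtered by complexes $C$ with $G_a(C)\succeq(-N,1)$. Such a group vanishes in the bidegrees $(0,-N)$ and $(1,-N)$. Both claims follow.
\end{proof}

\subsection{Two maps out of the full twist}\label{ss2}

We quote the cases $(p,q)=(n+1,n-1)$ and $(n,n)$ of \cite[Corollary 2.2]{Ren}. For every $n\geq1$,
$$H^{2n^2-2,\,6n^2-2n-4}(T(2n,2n))\cong\Z\cong H^{2n^2,\,6n^2-2n}(T(2n,2n)).$$
In our gradings these are the groups $G_1(\one_N)^{0,-N}$ and $G_1(\one_N)^{2,4-N}$. Both lie on the lowest diagonal. By \eqref{dual}, the groups $\Hom(F_N,\one)$ and $\Hom(F_N,\nu\one)$ are infinite cyclic. Choose generators
$$\alpha=\alpha_N\colon F_N\to\one,\qquad \beta=\beta_N\colon F_N\to\nu\one .$$
We may take $\alpha_2$ to be the projection of $\sigma^2$ to its oriented resolution. Let $\beta_0$ be the identity.

\begin{lemma}\label{eigen}
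Under the equivalence $F_N\cu_j\simeq\cu_jF_{N-2}$ we have $\alpha_N\cu_j=\pm\cu_j\alpha_{N-2}$ for $N\geq4$, and $\beta_N\cu_j=\pm\cu_j\beta_{N-2}$ for $N\geq2$.
\end{lemma}

\begin{proof}
The cup may or may not carry a dot, so
$$\Hom(\cu_jF_{N-2},\cu_j)\cong\Hom(F_{N-2},\one)\oplus\Hom(F_{N-2},q^{-2}\one).$$
The last group vanishes by \eqref{dual} and Proposition \ref{width}. Hence $\alpha_N\cu_j=m\,\cu_j\alpha_{N-2}$ for some integer $m$. It follows that $\alpha_N\circ(FS_j)=S_j\circ(\alpha_Ne_j)$ is divisible by $m$.

In bidegree $(0,-N)$ the map \eqref{onto} is onto, and so is the functional $\eta\circ\Tr\alpha_N$. Therefore $m=\pm1$. The argument for $\beta$ is the same in bidegree $(2,4-N)$. When $N=2$, surjectivity of $(S_1)_*$ in this bidegree holds because $G_1(\sigma^{-1})=H(\Tr\sigma)$ vanishes in homological degree $2$.
\end{proof}

\begin{corollary}\label{phi}
For $a\geq0$ and $N\geq 2$, the functional $\varphi_a=\eta\circ\Tr(\alpha^a\pi)$ induces an isomorphism $G_a(\rho^2)^{0,-N}\cong\Z$.
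\end{corollary}

\begin{proof}
By Proposition \ref{corner} it suffices to show that $\eta\circ\Tr(\alpha_N^a)$ maps $G_a(\one_N)^{0,-N}$ onto $\Z$. For $N=2$, evaluate it on the cycle $x\otimes x$ in the oriented resolution. For $N\geq4$, precompose it with $(S_j)_*$ and label the circle formed by $e_j$ with $x$. By Lemma \ref{eigen} the result is $\pm\eta\circ\Tr(\alpha_{N-2}^a)$, so induction applies.
\end{proof}

\subsection{The ratio of the two maps}\label{ss3}

From now on $N=2n\geq4$ and $B=\rho^2$. Let $R^{(i)}$ and $P^{(i)}$ be copies of $R$ and $P$ on the strands $2i-1,2i$, with $i$ read modulo $n$. Put $\RR=R^{(1)}R^{(2)}\cdots R^{(n)}$. Its factors commute, and its terms are shifts of $E=e_1e_3\cdots e_{N-1}$. We also write $\varepsilon\colon\RR\to\one$ for the product of the $n$ saddles.

By Lemma \ref{eigen}, $\beta E$ is a homotopy equivalence, hence so is $\beta\RR$. Define
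$$\Psi=(\alpha\RR)\circ(\beta\RR)^{-1}\colon\nu\RR\to\RR .$$
The same formula on two strands defines $\chi=(\alpha_2R)\circ(\beta_2R)^{-1}\colon\nu R\to R$. The kernel of $\alpha_2$ is $Q=[tq\,e\to t^2q^3e]$, and $QR\simeq Q$. So there is an exact triangle
\begin{equation}\label{chi}
Q\longrightarrow\nu R\stackrel{\chi}{\longrightarrow}R .
\end{equation}
Let $\chi_i$ denote $\chi$ acting on the factor $R^{(i)}$. The shift $\nu$ is even, so no signs arise when these maps are interchanged.

\begin{lemma}\label{homs}
\begin{enumerate}
\item The group $\Hom(\nu\RR,\RR)$ is free with basis $\chi_1,\dots,\chi_n$. The group $\Hom(\nu R^{(i)},R^{(i)})$ is infinite cyclic, generated by $\chi_i$.
\item On two strands, the maps $\chi R$ and $R\chi$ from $\nu RR$ to $RR$ are homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
The tangle $e$ is self-dual up to a shift, and $eP\simeq0$. Hence $\Hom(X,P^{(i)}Y)=0$ for every $Y$ whenever all terms of $X$ have the form $e_{2i-1}T$. Composition with $\varepsilon$ therefore identifies each of the groups $\Hom(\nu\RR,\RR)$, $\Hom(\nu R^{(i)},R^{(i)})$, $\Hom(RR,R)$ and $\Hom(\nu RR,RR)$ with the group of maps from the same source to $\one$.

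(1) The group $\Hom(R,\one)$ is generated by $\varepsilon$, and $\Hom(Q,\one)=0$. By \eqref{chi}, $\Hom(\nu R,\one)$ is generated by $\varepsilon\circ\chi$. The complex $\Tr R$ is
$$\cdots\stackrel{0}{\longrightarrow}t^{-2}q^{-5}A\stackrel{2x}{\longrightarrow}t^{-1}q^{-3}A\stackrel{0}{\longrightarrow}q^{-1}A .$$
The lowest diagonal of its homology is $\delta=-2$. It consists of $\Z$ in each even degree $\leq 0$ and $\Z_2$ in each odd degree $<0$. By the K\"unneth formula, the lowest diagonal of $H(\Tr\RR)$ is the $n$-th tensor power of this one. In homological degree $-2$ it is $\Z^n$ modulo torsion. By \eqref{dual}, the maps $\varepsilon\circ\chi_i$ form the dual basis. The same argument applies to $R^{(i)}$.

(2) The maps $\varepsilon R$ and $R\varepsilon$ from $RR$ to $R$ have the same composite with $\varepsilon$, so they are homotopic. Thus
$$(\varepsilon\varepsilon)\circ(\chi R)=\varepsilon\circ\chi\circ(R\varepsilon)=\varepsilon\circ\chi\circ(\varepsilon R)=(\varepsilon\varepsilon)\circ(R\chi),$$
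and the claim follows.
\end{proof}

Conjugation $c(X)=BXB^{-1}$ is a monoidal autoequivalence of the homotopy category. The braid $B$ carries each of our $n$ pairs of strands to the next one, cyclically. So $c(e_{2i-1})\simeq e_{2i+1}$, with indices modulo $N$. It follows that $P^{(i+1)}c(R^{(i)})$ and $R^{(i+1)}c(P^{(i)})$ are contractible. The maps
$$c(R^{(i)})\longleftarrow R^{(i+1)}c(R^{(i)})\longrightarrow R^{(i+1)}$$
induced by $\varepsilon$ therefore give an equivalence $\theta_i\colon c(R^{(i)})\to R^{(i+1)}$. By Lemma \ref{homs}(1), $\theta_i$ carries $c(\chi_i)$ to $\pm\chi_{i+1}$. We change the signs of $\chi_2,\dots,\chi_n$ so that this sign is $+$ for $1\leq i<n$.

\begin{proposition}\label{ratio}
We have $\Psi=\pm(\chi_1+\dots+\chi_n)$. Moreover, $\chi_1,\dots,\chi_n$ all induce the same map on $G_0(\RR B)$.
\end{proposition}

\begin{proof}
Write $\Psi=\sum m_i\chi_i$ with $m_i\in\Z$. We first multiply on the right by $E'=e_3e_5\cdots e_{N-1}$, using $\RR E'\simeq R^{(1)}E'$. For $i\geq2$ the map $\chi_iE'$ is null-homotopic, because $Re\simeq e$ and $\Hom(\nu e,e)=0$. On the other hand, Lemma \ref{eigen} gives $\Psi E'=\pm\chi_1E'$, and this map has infinite order. Hence $m_1=\pm1$.

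Next we show that $\Psi$ is invariant under $c$. Fix an equivalence $F\simeq\rho F\rho^{-1}$. Since $\alpha$ and $\beta$ generate infinite cyclic groups, conjugation by $\rho$ multiplies each of them by a sign. So conjugation by $B=\rho^2$ fixes both, and
$$c(\Psi)=(\alpha\,c(\RR))\circ(\beta\,c(\RR))^{-1}.$$
This expression is natural in $c(\RR)$, so any equivalence $c(\RR)\to\RR$ carries it to $\Psi$. Take the product of the $\theta_i$, followed by a reordering of the factors. We get
$$\sum_{i=1}^n m_i\chi_i=\sum_{i=1}^{n-1}m_i\chi_{i+1}\pm m_n\chi_1 .$$
Hence $m_1=\dots=m_n$, which proves the first claim.

For the second, let $i<n$ and write $\RR=R^{(i)}XR^{(i+1)}$, where $X$ is the product of the other factors. Moving $R^{(i)}$ around the closure and through $B$ gives
$$\Tr(R^{(i)}XR^{(i+1)}B)\simeq\Tr(XR^{(i+1)}c(R^{(i)})B)\simeq\Tr(XR^{(i+1)}R^{(i+1)}B).$$
Under this equivalence $\chi_{i+1}$ acts on the first copy of $R^{(i+1)}$, while $\chi_i$ becomes $\chi_{i+1}$ acting on the second copy. These maps are homotopic by Lemma \ref{homs}(2).
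\end{proof}

\subsection{$\Z_{n^a}$-torsion}\label{ss4}

We first record two facts about $G_a(R^{(1)}B)$. The closure of the flat tangle $\ca_{N-1}\cu_1$ is one inessential circle. By \eqref{m3} and \eqref{flat}, the term of $R$ in homological degree $-l$ therefore contributes
\begin{equation}\label{tail}
G_a(t^{-l}q^{-2l-1}e_1B)\cong q^{-N}(tq^2)^{N+2a-l}(1+q^2)\,\Z .
\end{equation}
This lies in homological degree $N+2a-l$, on the diagonals $-N$ and $2-N$.

Secondly, the saddles on $R^{(2)},\dots,R^{(n)}$ induce an isomorphism
\begin{equation}\label{spread}
G_a(\RR B)\cong G_a(R^{(1)}B).
\end{equation}
To see this, remove the factors $R^{(n)},\dots,R^{(2)}$ in turn. The cone of the step removing $R^{(i)}$ is $R^{(1)}\cdots R^{(i-1)}P^{(i)}B$. Filter it by the terms of $R^{(i-1)}$. With $X=R^{(1)}\cdots R^{(i-2)}$, each subquotient contributes a shift of
$$G_a(e_{2i-3}XP^{(i)}B)\cong G_a(XP^{(i)}Be_{2i-3})\cong G_a(XP^{(i)}e_{2i-1}B)=0 .$$

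\begin{proposition}\label{image}
The image of $\varepsilon_*\colon G_a(R^{(1)}B)^{0,-N}\to G_a(B)^{0,-N}\cong\Z$ is $n^a\Z$.
\end{proposition}

\begin{proof}
Let $a=0$. The closure of $\sigma_1^kB$ is $T(2,N+k)$. For $k=-N-1$ it is the unknot, and the exponent sum is $N-3$. So $G_0(\sigma_1^{-N-1}B)^{0,-N}$ is the group $H^{0,-3}$ of the unknot, which is zero. By \eqref{twist}, $\varepsilon_*$ is onto.

Now let $a\geq1$. By \eqref{spread} we may replace $R^{(1)}$ by $\RR$. Put $V=G_0(\RR B)$. The equivalence $\beta^a\RR$ identifies $G_a(\RR B)^{0,-N}$ with $V^{-2a,-N-4a}$. The definition of $\Psi$ and the interchange law give $\alpha^a\RR=\Psi^a\circ(\beta^a\RR)$. Under the isomorphism $\varphi_a$ of Corollary \ref{phi}, the image we want is therefore
$$\varphi_0\,\varepsilon_*\Psi_*^a\big(V^{-2a,-N-4a}\big).$$
By Proposition \ref{ratio}, $\Psi_*=\pm n(\chi_1)_*$ on $V$. By \eqref{tail}, the complex $Q$ of \eqref{chi}, placed on the first two strands, has $G_0(QB)$ in homological degrees $N+1$ and $N+2$. So by \eqref{chi} and \eqref{spread}, the map $(\chi_1)_*\colon V^{i-2,j-4}\to V^{i,j}$ is an isomorphism for $i\leq0$. Hence
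$$\Psi_*^a\big(V^{-2a,-N-4a}\big)=n^aV^{0,-N}.$$
The case $a=0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=-k$, and place $R_m$ on the first two strands. By \eqref{tail}, $d(G_a(R_mB))\geq-N$, so $G_a(R_mB)^{1,-N}=0$. Thus \eqref{twist} gives an exact sequence
\begin{equation}\label{final}
G_a(R_mB)^{0,-N}\longrightarrow G_a(B)^{0,-N}\longrightarrow G_a(\sigma_1^kB)^{0,-N}\longrightarrow0 .
\end{equation}
Since $m\geq N+2a+1$, the quotient $R/R_m$ contributes only in negative homological degrees, again by \eqref{tail}. So the first map in \eqref{final} has the same image as the map in Proposition \ref{image}. Therefore $G_a(\sigma_1^kB)^{0,-N}\cong\Z_{n^a}$.

It remains to undo the normalization. The braid $\rho^{aN}\sigma_1^kB$ has closure $T^{(k)}(2n,2an+2)$ and exponent sum $w=(2n-1)(2an+2)+k$. Multiplying $q^{-N}$ by $\Lambda_N^aq^w$ gives the bidegree $(i,j)$ in the statement.
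\end{proof}

The link $T^{(k)}(2n,2an+2)$ is a $2$-cable of $T(n,an+1)$. It is a knot for odd $k$ and has two components for even $k$, and different values of $k$ give different cables.

\begin{corollary}
For every $n\geq2$ there are infinitely many knots with a Khovanov homology group isomorphic to $\Z_n$. For every prime $p$, closed $2p$-braids have $\Z_{p^a}$-torsion for all $a\geq1$.
\end{corollary}

The flat $2$-cabling of $T(2,2s+1)$ is $T^{(-4s-2)}(4,4s+2)$, and $-4s-2\leq-2s-5$ when $s\geq2$. Taking $n=2$ and $a=s$ removes the bound $s\leq23$ of \cite{MPSWY}.

\begin{corollary}\label{two}
For every $s\geq2$, the flat $2$-cabling of $T(2,2s+1)$ has $H^{6s,16s}\cong\Z_{2^s}$. More generally, $H^{6s,20s+2+k}(T^{(k)}(4,4s+2))\cong\Z_{2^s}$ for all $k\leq-2s-5$.
\end{corollary}

The bidegree $(6s,16s)$ is one of the two predicted for $\Z_{2^s}$ in \cite[Subsection 3.4]{MPSWY}. We do not treat the other bidegree, or the smaller summands $\Z_{2^{s'}}$ that are also predicted there. By \cite{Sch}, the number of strands in Corollary \ref{two} cannot be lowered.

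\section{Torsion in reduced Khovanov homology and applications}\label{s4}

Let $\Ht$ denote reduced Khovanov homology, with any choice of base point, normalized so that the unknot has $\Z$ in bidegree $(0,0)$.

\begin{theorem}\label{reduced}
With the notation of Theorem \ref{main}, $\Ht^{i,j+1}(T^{(k)}(2n,2an+2))\cong\Z_{n^a}$.
\end{theorem}

\begin{proof}
We allow any $k\leq0$. Put $G=G_a(\sigma_1^kB)$, and let $\widetilde G$ be the reduced homology with the same shift. Let $\Omega$ be the set of bidegrees $(i,j)$ with $\delta<-N$, or with $\delta=-N$ and $i<0$. By \eqref{twist}, \eqref{tail} and Proposition \ref{corner}(2), $G$ vanishes on $\Omega$. Consider the exact sequence
$$\widetilde G^{i-1,j-1}\longrightarrow\widetilde G^{i,j+1}\longrightarrow G^{i,j}\longrightarrow\widetilde G^{i,j-1}.$$
If $(i,j)\in\Omega$, then $(i-1,j-2)\in\Omega$. So induction on $i$ gives
\begin{equation}\label{vanish}
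\widetilde G^{i,j+1}=0\quad\text{for all }(i,j)\in\Omega .
\end{equation}
For $(i,j)=(0,-N)$ the two outer terms of the sequence vanish by \eqref{vanish}. Hence $\widetilde G^{0,1-N}\cong G^{0,-N}$.
\end{proof}

\subsection{Arbitrary finite abelian groups}

\begin{theorem}\label{groups}
For every finite abelian group $\Gamma$ there are a knot $K$ and a bidegree $(i,j)$ such that $\Gamma$ is a direct summand of both $H^{i,j}(K)$ and $\Ht^{i,j+1}(K)$.
\end{theorem}

\begin{proof}
A base point makes the Khovanov complex $C(K)$ a complex of free $A$-modules. Up to a fixed shift, the reduced complex is $C(K)\otimes_A\Z$, and $C(K\#K')\cong C(K)\otimes_AC(K')$ \cite{Kho2}. By a \emph{free summand} of $K$ we mean a direct summand of $C(K)$, up to homotopy equivalence, that is a shift of $A$.

The knot $K_n=T^{(-2n-3)}(2n,2n+2)$ has a free summand. Indeed, for $-2n-3\leq k\leq0$ the terms \eqref{tail} that occur for $T^{(k)}(2n,2n+2)$ lie in homological degrees at least $2n^2-2\geq6$ before normalization. So in degrees at most $1$, the homology of $K_n$ is a $q$-shift of that of the positive braid knot $T^{(-1)}(2n,2n+2)$. A positive braid knot has $H^i=0$ for $i<0$, $H^0\cong A$ and $H^1=0$ \cite{Sto1}. The dual of $C(K_n)$ thus has top homology group $A$, which is free and so splits off.

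Write $C(K_n)\simeq A_n\oplus C_n$, where $A_n$ is this free summand. By Theorems \ref{main} and \ref{reduced}, the reduced and unreduced homology of $C_n$ contain $\Z_n$. Its bidegree differs by $(2n^2-2,\,2n^2+2n-4)$ from that of the lowest generator of the corresponding homology of $A_n$.

The reduced homology of $T(3,4)$ is free of rank five, with generators in bidegrees $(0,6)$, $(2,10)$, $(3,12)$, $(4,12)$ and $(5,16)$. After Gaussian elimination, $C(T(3,4))$ has these five generators over $A$, and its differential is divisible by $x$. For degree reasons the differential can only join $(2,10)$ to $(3,12)$. So $T(3,4)$ has three free summands, whose bidegrees differ from the first by $(0,0)$, $(4,6)$ and $(5,10)$. These vectors span a lattice of index $10$, which contains $10\Z^2$. Given any finite subset of $10\Z^2$, a connected sum $J$ of sufficiently many copies of $T(3,4)$ therefore has free summands along a translate of that subset.

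Now $\Gamma$ is a direct summand of some $\Z_{n_1}\oplus\dots\oplus\Z_{n_r}$ with every $n_l$ divisible by $5$. The complex of $K_{n_1}\#\cdots\#K_{n_r}$ has the direct summand
$$\bigoplus_l\Big(C_{n_l}\otimes_A\bigotimes_{m\neq l}A_{n_m}\Big).$$
It contains the groups $\Z_{n_l}$ in bidegrees that are congruent modulo $10\Z^2$. Tensoring its $l$-th term with a suitable free summand of $J$ moves them all to one bidegree. So $K=K_{n_1}\#\cdots\#K_{n_r}\#J$ has the required property.
\end{proof}

\subsection{Rasmussen invariants}

Let $s_\F$ be the Rasmussen invariant \cite{Ras} over a field $\F$. Its dependence on $\F$ is discussed in \cite{LS}. Lewark and Zibrowius \cite{LZ} used twisted Whitehead doubles of torus knots to distinguish these invariants for small primes, and we use the same kind of knots. Let $D_n$ be the positive Whitehead double of $T(n,n+1)$ with $n^2-1$ twists.

\begin{corollary}\label{ras}
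For $n\geq2$, we have $s_\F(D_n)=2$ if the characteristic of $\F$ divides $n$, and $s_\F(D_n)=0$ otherwise. Consequently $s_{\mathbb Q},s_{\F_2},s_{\F_3},s_{\F_5},\dots$ are linearly independent.
\end{corollary}

\begin{proof}
The knot $D_n$ has genus one and is unknotted by changing a positive crossing. So $s_\F(D_n)\in\{0,2\}$. Let $\mathcal B$ be reduced Bar-Natan homology over $\F[h]$, where $h$ has quantum degree $-2$. The invariant $s_\F$ is the largest quantum degree of a non-torsion class in $\mathcal B^0$.

The link $L=T^{(-2n-2)}(2n,2n+2)$ bounds an annulus with core $T(n,n+1)$ and framing $n^2-1$. Orient $L$ as this boundary. Cutting the annulus gives a saddle from the unknot $U$ to $L$. It sends the generator of $\mathcal B(U)$ to a non-torsion class $v\in\mathcal B^{0,-1}(L)$. The bidegree $(0,-1)$ corresponds to $(0,1-N)$ in $\widetilde G$.

By \eqref{tail}, \eqref{final} and the proof of Theorem \ref{reduced}, $\Ht^{0,-1}(L)\cong\Z$. On integral reduced homology the saddle has cokernel $\Z_n$ in this bidegree, by the skein exact sequence and Theorem \ref{reduced} for $k=-2n-3$. So $v$ is divisible by $h$ exactly when $n=0$ in $\F$.

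By \eqref{vanish} and universal coefficients, $\Ht^{-1,j-2}(L;\F)=0$ for $j\leq-1$. Hence $h$ is injective on $\mathcal B^{0,j}(L)$ for $j\leq-1$. As the linking number of $L$ is nonzero, $\mathcal B^0(L)$ has rank one. It follows that $\mathcal B^{0,-1}(L)=\F v$.

Suppose $s_\F(D_n)=2$. The saddle from $D_n$ to $L$ that resolves the clasp produces a non-torsion class $g\in\mathcal B^{0,1}(L)$. Then $hg$ is a nonzero multiple of $v$, so $n=0$ in $\F$.

Conversely, suppose $v=hg$. Simplifying the clasp presents the Bar-Natan complex of $D_n$ as
$$q\,C(L)\stackrel{\partial}{\longrightarrow}tq^3C(L)\longrightarrow t^2q^4C(U),$$
where $\partial$ is the difference of the dots on the two sides of the annulus. Since $v$ comes from the saddle joining these sides, $\partial v=0$. Thus $h\,\partial g=0$, and so $\partial g=0$ in $\mathcal B^{0,-1}(L)$. The remaining obstruction to lifting $g$ lies in $\mathcal B^{-1}(U)=0$. So $g$ lifts to a non-torsion class in $\mathcal B^{0,2}(D_n)$, and $s_\F(D_n)=2$.

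Linear independence follows by evaluating on the knots $D_p$ for $p$ prime, and on the trefoil.
\end{proof}

Corollary \ref{ras} agrees with the values $\vartheta_0(T(2,3))=3$, $\vartheta_2(T(2,3))=4$ and $\vartheta_2(T(3,4))=8$ computed in \cite{LZ}.

Our examples with $p$-torsion need $2p$ strands, and we have not been able to bound this number independently of $p$. We also leave open the conjectures on the untwisted torus links $T(m,m+1)$ and $T(m,m+2)$ in \cite{MPSWY,PS}.

\begin{problem}
Is there an integer $b$ such that closed $b$-braids have $p$-torsion in Khovanov homology for every prime $p$? Can one take $b=4$?
\end{problem}

\begin{thebibliography}{MPSWY}

\bibitem[BN1]{BN1} D. Bar-Natan, Khovanov's homology for tangles and cobordisms, \emph{Geom. Topol.} 9 (2005), 1443--1499.

\bibitem[BN2]{BN2} D. Bar-Natan, Fast Khovanov homology computations, \emph{J. Knot Theory Ramifications} 16 (2007), 243--255.

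\bibitem[CK]{CK} B. Cooper, V. Krushkal, Categorification of the Jones--Wenzl projectors, \emph{Quantum Topol.} 3 (2012), 139--180.

\bibitem[EH]{EH} B. Elias, M. Hogancamp, Categorical diagonalization, arXiv:1707.04349.

\bibitem[Hog]{Hog} M. Hogancamp, Idempotents in triangulated monoidal categories, arXiv:1703.01001.

\bibitem[Kho1]{Kho1} M. Khovanov, A categorification of the Jones polynomial, \emph{Duke Math. J.} 101 (2000), 359--426.

\bibitem[Kho2]{Kho2} M. Khovanov, Patterns in knot cohomology I, \emph{Exp. Math.} 12 (2003), 365--374.

\bibitem[LS]{LS} R. Lipshitz, S. Sarkar, A refinement of Rasmussen's $s$-invariant, \emph{Duke Math. J.} 163 (2014), 923--952.

\bibitem[LZ]{LZ} L. Lewark, C. Zibrowius, Rasmussen invariants of Whitehead doubles and other satellites, arXiv:2208.13612.

\bibitem[Man]{Man} N. Manikandan, Reduced even and odd Khovanov homology of positive and $0$-adequate links, arXiv:2610.08583.

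\bibitem[MPSWY]{MPSWY} S. Mukherjee, J. H. Przytycki, M. Silvero, X. Wang, S. Y. Yang, Search for torsion in Khovanov homology, \emph{Exp. Math.} 27 (2018), 488--497; arXiv:1701.04924.

\bibitem[MS]{MS} S. Mukherjee, D. Sch\"utz, Arbitrarily large torsion in Khovanov cohomology, \emph{Quantum Topol.} 12 (2021), 243--264.

\bibitem[Muk]{Muk} S. Mukherjee, On odd torsion in even Khovanov homology, arXiv:1906.06278.

\bibitem[PS]{PS} J. H. Przytycki, R. Sazdanovi\'c, Torsion in Khovanov homology of semi-adequate links, \emph{Fund. Math.} 225 (2014), 277--304.

\bibitem[Ras]{Ras} J. Rasmussen, Khovanov homology and the slice genus, \emph{Invent. Math.} 182 (2010), 419--447.

\bibitem[Ren]{Ren} Q. Ren, Lee filtration structure of torus links, arXiv:2305.16089.

\bibitem[Roz]{Roz} L. Rozansky, A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$, arXiv:1011.1958.

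\bibitem[Sch]{Sch} D. Sch\"utz, On the Khovanov homology of $3$-braids, arXiv:2501.11547.

\bibitem[Sto1]{Sto1} M. Sto\v{s}i\'c, Homological thickness and stability of torus knots, \emph{Algebr. Geom. Topol.} 7 (2007), 261--284.

\bibitem[Sto2]{Sto2} M. Sto\v{s}i\'c, Homology of torus links, arXiv:math/0606656.

\end{thebibliography}

\end{document}
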